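\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{rk}[theo]{Remark}
\newtheorem{conj}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Brownian polymers on $\R^d$]{The law of large numbers for Brownian polymers on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the speed of the Brownian polymer, a diffusion whose drift is the convolution of a function $f$ with its own occupation measure. Durrett and Rogers conjectured, on the line, that the speed vanishes when $f$ is odd and compactly supported. We prove this statement in every dimension $d\geq3$, with an exponential bound. For isotropic $f$ we prove it in every dimension $d\geq2$, and a decay of order $|x|^{-\beta}$ with $\beta>3/2$ suffices. The polymer starts from an empty past, and nothing is assumed on the sign, the strength or the Fourier transform of $f$. We also show that $X_t/t$ converges almost surely for every compactly supported $f$, in every dimension. The value of the limit on the line remains open. Finally, we apply the method to the true self-avoiding walk on $\Z^d$, $d\geq2$.
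\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the speed of the `Brownian polymer' on $\R^d$, the solution of
\begin{equation}\label{sde}
\dd X_t=\dd B_t+\Big(\int_0^tf(X_t-X_s)\,\dd s\Big)\dd t,\qquad X_0=0,
\end{equation}
where $B$ is a standard Brownian motion and $f:\R^d\to\R^d$. When $f$ is odd, $X$ and $-X$ have the same law. This does not force the speed to vanish. A repulsive polymer is pushed forward by its own trail, and it might choose a direction at random and keep it forever. We show that for a short-range isotropic interaction this cannot happen if $d\geq2$, and that oddness alone rules it out if $d\geq3$.

\subsection{Previous results on Brownian polymers}
Durrett \& Rogers \cite{duR} proposed \eqref{sde} as a model for the end of a growing polymer, and bounded $\limsup|X_t|/t$ for compactly supported $f$. Two of their conjectures on the line have been solved. Cranston \& Mountford \cite{crM} obtained a positive speed for nonnegative, nonzero $f$ of compact support. Mountford \& Tarr\`es \cite{moT} treated $f(x)=x/(1+|x|^{1+\beta})$ with $0<\beta<1$, where the polymer does break the symmetry and escapes like $\pm ct^{2/(1+\beta)}$. The remaining conjecture is the following, in the form given in \cite{kur,moT}. (In \cite{pema,ttv}, $f$ is also assumed to be repulsive.)

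\begin{conj}[\cite{duR}]\label{conj}
Let $d=1$. If $f$ is odd and compactly supported, then $X_t/t\to0$ a.s.
\end{conj}

Kurtzmann \cite{kur} quotes it to show how little is understood when the drift does not dominate the noise. Her own results extend the ODE method of Bena\"im, Ledoux \& Raimond \cite{beLR} to $\R^d$, for a normalized occupation measure and in the presence of a confinement potential.

Later progress on the unconfined process rests on a discovery of Tarr\`es, T\'oth \& Valk\'o \cite{ttv}. Suppose that $f=-\nabla V$ with $V$ of positive type, and add a suitable Gaussian field to the drift. The environment seen from the polymer is then stationary and ergodic. In this regime the speed is zero \cite{ttv}, there is a central limit theorem for $d\geq3$ \cite{htv}, and for $d=2$ there are superdiffusive bounds \cite{toV} and a weak-coupling invariance principle \cite{caG}. These theorems need the Gaussian field, which the polymer keeps meeting for all time, and they do not apply to \eqref{sde}. For the repulsive polymer \eqref{sde} in dimension $d\geq2$, we know of no earlier upper bound better than the linear one.

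\subsection{Statement of the problem}
We ask whether $X_t/t$ converges, and which values the limit can take.

\subsubsection{Assumptions on the interaction}
Throughout, $f$ is bounded and Lipschitz, and $\|f\|$ is its supremum norm. For $r\in\R$, set
$$\bar f(r):=\sup_{|x|\geq r}|f(x)|,\qquad F(r):=\int_r^\infty\bar f(s)\,\dd s.$$
We use one of two hypotheses:
\begin{itemize}
\item[\textbf{(H)}] (\textit{decay}) $\int_0^\infty F(r)^2\,\dd r<\infty$;
\item[\textbf{(HC)}] (\textit{finite range}) $f$ has compact support.
\end{itemize}
We call $f$ \textit{isotropic} if it commutes with all rotations.

\begin{rk}
1) \textbf{(H)} holds if $|f(x)|\leq C(1+|x|)^{-\beta}$ with $\beta>3/2$.

2) The process $X_{a^2t}/a$ solves \eqref{sde} with the interaction $a^3f(a\,\cdot)$. Under \textbf{(HC)} we therefore assume that $f(x)=0$ for $|x|\geq1$.
\end{rk}

\subsubsection{Results}
We say that $X$ is \textit{sub-ballistic} if, for every $\varepsilon>0$, there is $c>0$ such that
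\begin{equation}\label{subbal}
\PP\Big(\sup_{s\leq t}|X_s|\geq\varepsilon t\Big)\leq e^{-ct}\qquad\text{for all large }t.
\end{equation}
By the Borel--Cantelli lemma, this implies $X_t/t\to0$ a.s.

\begin{theo}\label{th:odd}
Suppose \textbf{(HC)}. If $d\geq3$ and $f$ is odd, then $X$ is sub-ballistic. The same holds if $d=2$ and $f$ commutes with a rotation other than $\pm Id$.
\end{theo}

\begin{theo}\label{th:iso}
Suppose \textbf{(H)}. If $d\geq2$ and $f$ is isotropic, then $X$ is sub-ballistic.
\end{theo}

Theorem \ref{th:iso} covers, at any coupling strength, the self-repelling polymer with a Gaussian kernel and the interaction $x/(1+|x|^{1+\beta})$ with $\beta>3/2$. Theorem \ref{th:odd} goes with a law of large numbers that needs no symmetry.

\begin{theo}\label{th:lln}
Suppose \textbf{(HC)}, and let $d\geq1$. Then $X_t/t$ converges a.s., and the limit belongs to $\mathcal V\cup\{0\}$ for a deterministic set $\mathcal V\subset\R^d\setminus\{0\}$ with the following properties.

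1) $\mathcal V$ has at most two elements. If it has two, they point in opposite directions.

2) If $d\geq3$, then $\mathcal V$ has at most one element.
\end{theo}

The method also applies on the lattice. Let $w:\{0,1,\dots\}\to(0,\infty)$. Consider the walk on $\Z^d$ which starts at $0$ and jumps to a neighbour $y$ with probability proportional to $w(L_n(y))$, where $L_n(y)$ is the number of visits to $y$ before time $n$. For $w(k)=e^{-gk}$, $g>0$, this is the true self-avoiding walk of Amit, Parisi \& Peliti \cite{app}.

\begin{theo}\label{th:walk}
For every $w$ and every $d\geq2$, this walk is sub-ballistic.
\end{theo}

Conjecture \ref{conj} itself is not settled here. For $d=1$, and for $d=2$ when $f$ is merely odd, we prove that the limit exists and lies in a set $\{0,v,-v\}$, but not that $v=0$.

\subsection{Outline of contents}
Section 2 compares polymers with different pasts. Section 3 explains the method, states four propositions, and deduces Theorems \ref{th:odd}--\ref{th:lln} from them. Section 4 studies the event of ballistic escape in a given direction, and completes the proof of Theorem \ref{th:iso}. Section 5 builds a regeneration structure, which Section 6 uses to exclude opposite velocities for $d\geq3$. Section 7 contains the proof of Theorem \ref{th:walk}.

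\section{Preliminaries and Tools}

\subsection{The polymer with a given past}
We work on the canonical path space, with filtration $(\mathcal F_t)$. For a finite measure $\eta$ on $\R^d$, let $\PP_\eta$ be the law of the solution of
$$\dd X_t=\dd B_t+b_t\,\dd t,\qquad b_t:=f*\eta(X_t)+\int_0^tf(X_t-X_s)\,\dd s,\qquad X_0=0.$$
The law of \eqref{sde} is $\PP:=\PP_0$. On bounded time intervals the drift is bounded and Lipschitz in the path. Hence there is a unique strong solution, and $\PP_\eta$ is equivalent to Wiener measure on each $\mathcal F_t$.

Put $\theta_tX:=X_{t+\cdot}-X_t$ and $\eta_t:=\int_0^t\delta_{X_s-X_t}\dd s$. Under $\PP$, for a stopping time $T$, the conditional law of $\theta_TX$ given $\mathcal F_T$ is $\PP_{\eta_T}$ on $\{T<\infty\}$. An event $E$ is \textit{invariant} if $\one_E(\theta_tX)=\one_E(X)$ for all $t$.

\begin{lemma}\label{girsanov}
Let $T\leq\infty$ be a stopping time and $A\in\mathcal F_T$. Suppose that $\int_0^T|f*\eta(X_t)|^2\dd t\leq M$ on $A$. Then
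$$\PP_\eta(A)\geq e^{-M}\PP(A)^2\qquad\text{and}\qquad\PP(A)\geq e^{-M}\PP_\eta(A)^2.$$
\end{lemma}
\begin{proof}
Let $M'>M$, and let $\sigma\leq\infty$ be the time at which the integral reaches $M'$. Since $A\subset\{T\leq\sigma\}$, we have $A\in\mathcal F_\sigma$. By Girsanov's theorem the two laws are equivalent on $\mathcal F_\sigma$. Each density is the stochastic exponential of a martingale with bracket at most $M'$, so its second moment is at most $e^{M'}$. Apply the Cauchy--Schwarz inequality and let $M'\downarrow M$.
\end{proof}

\subsection{Levels and light pasts}
Fix a unit vector $\ell$. The \textit{level} of a point $x$ is $x\cdot\ell$. For integers $r\geq0$, write
$$Y_t:=X_t\cdot\ell,\qquad T_r:=\inf\{t:Y_t\geq r\},\qquad\tau_r:=T_{r+1}-T_r.$$
Our main object is the invariant event
$$A_\ell:=\Big\{\liminf_{t\to\infty}Y_t/t>0\Big\}.$$
It is the increasing union of the events $\mathcal C_K:=\{Y_t\geq t/K-K\text{ for all }t\}$, $K\geq1$.

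Let $\mathcal L_K$ be the set of finite measures $\eta$ carried by $\{x\cdot\ell\leq0\}$ such that $\eta(x\cdot\ell\geq-s)\leq K(s+1)$ for all $s\geq0$. An integer level $r$ is \textit{$K$-light} if $T_r<\infty$ and $T_r-T_{r-j}\leq Kj$ for $1\leq j\leq r$. In that case $\eta_{T_r}\in\mathcal L_K$.

Since $\bar f$ is nonincreasing, every $\eta\in\mathcal L_K$ satisfies
\begin{equation}\label{push}
|f*\eta(x)|\leq K\bar f(x\cdot\ell)+KF(x\cdot\ell)\leq KF(x\cdot\ell-1),\qquad x\in\R^d.
\end{equation}

\begin{lemma}\label{light}
Suppose \textbf{(H)}. For every $K\geq1$ there is $c_K>0$ with the following property. Let $\eta\in\mathcal L_K$, let $T\leq\infty$ be a stopping time, and let $A\in\mathcal F_T$ be an event on which $Y_t\geq t/K-K$ for all $t<T$. Then
$$\PP_\eta(A)\geq c_K\PP(A)^2\qquad\text{and}\qquad\PP(A)\geq c_K\PP_\eta(A)^2.$$
\end{lemma}
\begin{proof}
By \eqref{push}, Lemma \ref{girsanov} applies with $M=K^3\int_{-K-1}^\infty F(r)^2\dd r$.
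\end{proof}

\subsection{Counting Brownian increments}
For a Brownian motion $B$, let $\sigma_0=0$ and $\sigma_{i+1}=\inf\{t>\sigma_i:|B_t-B_{\sigma_i}|=1/4\}$. The increments of $(\sigma_i)$ are i.i.d.\ and positive, with mean $1/16$ in dimension one. If $|B_t-B_s|\geq1/2$, then $(s,t]$ contains some $\sigma_i$. Therefore:
\begin{equation}\label{count}
\begin{array}{c}
\text{if $B$ moves by at least $1/2$ over each of $n$ non-overlapping}\\
\text{subintervals of $[0,t]$, then $\sigma_n\leq t$.}
\end{array}
\end{equation}
The subintervals may depend on the whole path.

Let $N(A)$ be the least number of closed unit balls needed to cover a set $A$.

\begin{lemma}\label{cover}
Under \textbf{(HC)}, $N(X[0,t])=O(t)$ $\PP$-a.s.
\end{lemma}
\begin{proof}
Let $\varrho_0=0$, and let $\varrho_{i+1}$ be the first time after $\varrho_i$ at which $X$ is at distance at least $4$ from all of $X_{\varrho_0},\dots,X_{\varrho_i}$. The balls of radius $4$ around the points $X_{\varrho_i}$ with $\varrho_i\leq t$ cover $X[0,t]$. It is thus enough to count the indices $i$ with $\varrho_{i+1}\leq t$.

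The open balls $B(X_{\varrho_i},2)$ are disjoint, so at most $t$ of them are occupied for a time greater than $1$ before $t$. Let $\varrho_i'\in(\varrho_i,\varrho_{i+1})$ be the exit time from $B(X_{\varrho_i},1)$. At most $2\|f\|t$ indices satisfy $\|f\|(\varrho'_i-\varrho_i)>1/2$. For every other index, $|b_s|\leq\|f\|$ on $[\varrho_i,\varrho_i']$, and so $|B_{\varrho_i'}-B_{\varrho_i}|\geq1/2$. By \eqref{count} and the law of large numbers, there are $O(t)$ such indices.
\end{proof}

\section{Main results}

\subsection{Former tools and general idea}
Several ideas come from random walks in random environment. Sznitman \& Zerner \cite{szZ} obtain a velocity from regeneration times. Zerner \cite{zer} shows that a walk with positive upper speed in some direction must be transient in it. The coin tosses of Section 5 follow Comets \& Zeitouni \cite{coZ} and Shen \cite{shen}. Berger \cite{ber} excludes two opposite velocities for $d\geq5$, by showing that a walk can avoid an independent backward path forever. (For those walks, the directional zero--one law for $d\geq3$ is the subject of the recent preprint \cite{oai}.) Turning a ballistic path to reach a contradiction is also the strategy of Duminil-Copin \& Hammond \cite{duH} for the uniform self-avoiding walk. Finally, \textbf{(H)} is analogous to the square-summability condition of Johansson \& \"Oberg \cite{joO} for chains with long memory.

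The polymer has no fixed environment, its drift is unbounded, and under \textbf{(H)} it never stops feeling its past. What we use instead is that a fast path has many light levels. At such a level, by Lemma \ref{light}, the past can be erased at bounded cost, provided the future is fast too. A ballistic polymer therefore has infinitely many chances to adopt any other ballistic behaviour in the same half-space.

This leaves only the reversal of direction, in which the polymer must pass its own trail. For $d=3$ the transversal distance between the two strands is a planar random walk, so one cannot expect to avoid an infinite trail. We show that a trail of length $k$ is avoided with a probability whose square is not summable in $k$, and that this is enough.

\subsection{New tools: ballistic escape and its velocity}
The first two propositions are proved in Section 4, the third in Section 5 and the fourth in Section 6.

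\begin{propo}\label{atom}
Suppose \textbf{(H)}. Let $E\subset A_\ell$ be an invariant event with $\PP(E)>0$. Then $E$ occurs a.s.\ on $\{\limsup Y_t/t>0\}$. In particular $E=A_\ell$ a.s.
\end{propo}

\begin{propo}\label{expo}
Suppose \textbf{(H)} and $\PP(A_\ell)=0$. Then, for every $a\geq1$,
$$\limsup_{n\to\infty}\frac1n\log\PP(T_n\leq an)<0.$$
\end{propo}

\begin{propo}\label{velocity}
Suppose \textbf{(HC)} and $\PP(A_\ell)>0$. Then there is a vector $v$ with $v\cdot\ell>0$ and $\PP(X_t/t\to v)>0$.
\end{propo}

From now on, $\mathcal V:=\{v\neq0:\PP(X_t/t\to v)>0\}$.

\begin{propo}\label{opposite}
Suppose \textbf{(HC)} and $d\geq3$. Then $\mathcal V$ does not contain two vectors of opposite directions.
\end{propo}

\subsection{The speed of the polymer}
If $\sup_{s\leq t}|X_s|\geq\varepsilon t$, then the level $\lfloor\varepsilon t/\sqrt d\rfloor$ has been reached by time $t$ in one of the directions $\pm e_i$. Proposition \ref{expo} therefore gives, under \textbf{(H)},
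\begin{equation}\label{criterion}
\PP(A_{\pm e_i})=0\text{ for }1\leq i\leq d\quad\Longrightarrow\quad X\text{ is sub-ballistic.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:iso}]
The law of $X$ is invariant under rotations, so $\PP(A_\ell)$ does not depend on $\ell$. Suppose that it is positive, and take an integer $n>1/\PP(A_\ell)$. Let $R$ be the rotation of angle $\pi/n!$ in a plane containing $\ell$. Two of the events $A_{R^i\ell}$, $0\leq i\leq n$, intersect with positive probability. Their intersection is invariant, so they coincide a.s.\ by Proposition \ref{atom}. By rotation invariance there is thus $1\leq k\leq n$ such that $A_{R^i\ell}=A_{R^{i+k}\ell}$ a.s.\ for all $i$. Since $k$ divides $n!$, we get $A_\ell=A_{-\ell}$ a.s. These two events are disjoint, which is a contradiction. We conclude by \eqref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lln}]
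Let $\ell=\pm e_i$. If $\PP(A_\ell)=0$, then $\limsup Y_t/t\leq0$ a.s.\ by Proposition \ref{expo}. Otherwise Propositions \ref{velocity} and \ref{atom} show that $X_t/t$ converges to an element of $\mathcal V$ a.s.\ on $\{\limsup Y_t/t>0\}$. Outside these $2d$ events, $X_t/t\to0$.

If $v,v'\in\mathcal V$ do not point in opposite directions, there is $\ell$ with $v\cdot\ell>0$ and $v'\cdot\ell>0$. By Proposition \ref{atom}, both $\{X_t/t\to v\}$ and $\{X_t/t\to v'\}$ equal $A_\ell$ a.s., so $v=v'$. This proves 1), and Proposition \ref{opposite} gives 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:odd}]
The set $\mathcal V$ is preserved by every orthogonal map that commutes with $f$. In the first case it is symmetric and has at most one element. In the second case it lies on a line through $0$ and is preserved by a rotation that fixes no such line. In both cases $\mathcal V=\emptyset$. By Proposition \ref{velocity}, $\PP(A_\ell)=0$ for all $\ell$, and \eqref{criterion} applies.
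\end{proof}

\section{Study of the events $A_\ell$}
In this section we assume \textbf{(H)}.

\subsection{Invariant subsets of $A_\ell$}
\begin{proof}[Proof of Proposition \ref{atom}]
Let $K$ be an integer so large that $\PP(E\cap\mathcal C_K)>0$. If the level $r$ is $K$-light, the invariance of $E$ and Lemma \ref{light} give
$$\PP(E\mid\mathcal F_{T_r})=\PP_{\eta_{T_r}}(E)\geq c_K\PP(E\cap\mathcal C_K)^2.$$
Since $T_r\uparrow\infty$, the left side converges a.s.\ to $\one_E$. So $E$ occurs a.s.\ on the event that there are infinitely many $K$-light levels.

If $\limsup Y_t/t>0$, then all $T_r$ are finite and $\liminf T_r/r<\infty$. For all large $K$, the sequence $T_r-Kr$ is then unbounded below. Each of its infinitely many running minima is a $K$-light level.
\end{proof}

\subsection{From steady progress to ballistic escape}
For constants $K,K',\delta$ and an integer $m$, define
$$G_m:=\{T_{j+1}\leq K(j+1)\text{ and }\tau_j\leq\delta j+K'\text{ for }0\leq j<m\}\in\mathcal F_{T_m}.$$

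\begin{lemma}\label{steady}
Suppose $\PP(A_\ell)=0$. For every $K\geq1$ there is $\delta>0$ such that, for every $K'>0$, some $m$ satisfies
$$\sup_{\eta\in\mathcal L_K}\PP_\eta(G_m)\leq1/4.$$
\end{lemma}
\begin{proof}
We first show that deep backtracks are unlikely on $G_m$. Let $\eta\in\mathcal L_K$ and $6\leq j<m$. For $k\geq0$, at times $t\leq T_{j+1}$ with $Y_t\in[k,k+1]$, inequality \eqref{push} gives
$$|b_t|\leq g_k:=KF(-1)+\int_0^{T_{j+1}}\bar f\big(\mathrm{dist}(Y_s,[k,k+1])\big)\dd s.$$
For every $y$ we have $\sum_k\bar f(\mathrm{dist}(y,[k,k+1]))\leq3\|f\|+2F(0)$. Hence $\sum_{k=0}^{j-1}g_k\leq C_1j$ on $G_m$, for a constant $C_1\geq1$ depending only on $K$ and $f$. We set $\delta:=1/(576C_1)$.

Assume also $j\geq K'/\delta$, so that $\tau_j\leq2\delta j$ on $G_m$. Suppose that $G_m$ occurs and that $Y$ visits $j/2$ during $[T_j,T_{j+1}]$. There are at least $j/3$ intervals $[k,k+1]\subset[j/2,j]$. Each is crossed downwards, between the last visit to $k+1$ that precedes the first visit to $k$ after $T_j$, and that first visit. These crossings do not overlap in time. At most $j/12$ of them have $g_k>12C_1$, and at most $j/12$ last longer than $24\delta$. During each of the others, the drift contributes at most $288C_1\delta=1/2$, so $B\cdot\ell$ moves by at least $1/2$.

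Apply \eqref{count} to $B\cdot\ell$ restarted at $T_j$. We get $\sigma_{\lceil j/6\rceil}\leq2\delta j\leq j/288$, whereas this sum of i.i.d.\ positive variables has mean at least $j/96$. Consequently
\begin{equation}\label{back}
\PP_\eta\big(G_m,\ Y\text{ visits }j/2\text{ during }[T_j,T_{j+1}]\big)\leq e^{-cj},
\end{equation}
with an absolute constant $c>0$.

Now suppose that, for every $m$, some $\eta\in\mathcal L_K$ has $\PP_\eta(G_m)>1/4$. Choose an integer $J\geq\max(6,K'/\delta)$ with $\sum_{j\geq J}e^{-cj}\leq1/16$. For $t\leq KJ$, inequality \eqref{push} gives $|b_t|\leq C(1+|Y_t|)$, with $C$ independent of $\eta$. By Gronwall's lemma there is $K''$, independent of $\eta$, such that
$$\PP_\eta\Big(\sup_{t\leq KJ}|Y_t|>K''\Big)\leq1/16.$$
Let $m>J$. Remove from $G_m$ this event and the events in \eqref{back} for $J\leq j<m$. What remains has probability at least $1/8$. On it, $Y_t\geq-K''$ for $t\leq T_J\leq KJ$. For $t\in[T_j,T_{j+1}]$ with $J\leq j<m$, we have $Y_t\geq j/2\geq t/(2K)-1/2$. So there is $\tilde K\geq K$, independent of $m$ and $\eta$, such that
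$$\PP_\eta\big(T_m<\infty,\ Y_t\geq t/\tilde K-\tilde K\text{ for }t\leq T_m\big)\geq1/8.$$
By Lemma \ref{light}, the same event has $\PP$-probability at least $c_{\tilde K}/64$. As $m\to\infty$ these events decrease to $\mathcal C_{\tilde K}$. Hence $\PP(A_\ell)>0$, a contradiction.
\end{proof}

\subsection{The exponential bound}
\begin{proof}[Proof of Proposition \ref{expo}]
Suppose that $\PP(T_n\leq an)\geq e^{-o(n)}$ along a sequence of values of $n$. Let $\PP^n:=\PP(\,\cdot\mid T_n\leq an)$ and
$$\lambda_n:=\frac1n\sum_{r=0}^{n-1}\PP^n(\tau_r\in\cdot\,).$$
These probability measures have mean at most $a$. Along a subsequence they converge weakly to a law $\lambda$ with finite mean. Take $K=20a$, and take $\delta$ from Lemma \ref{steady}. Then choose $K'$ with
$$\sum_{j\geq0}\lambda\big([\delta j+K',\infty)\big)\leq1/10,$$
and finally take $m$ from Lemma \ref{steady}.

Let $H_r$ be the event that $r$ is $K$-light and $\theta_{T_r}X\in G_m$. Then $H_r\in\mathcal F_{T_{r+m}}$ and $\PP(H_r\mid\mathcal F_{T_r})\leq1/4$. The Azuma--Hoeffding inequality, applied in each residue class modulo $m$, gives
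\begin{equation}\label{azuma}
\PP\Big(\sum_{r<n}\one_{H_r}\geq n/2\Big)\leq m\,e^{-\lfloor n/m\rfloor/8}.
\end{equation}

We now count the same events under $\PP^n$. For $r\leq n-m$, the event $H_r$ can fail in only three ways:
\begin{itemize}
\item[i)] $T_r-T_{r-j}>Kj$ for some $1\leq j\leq r$;
\item[ii)] $T_{r+j}-T_r>Kj$ for some $1\leq j\leq m$;
\item[iii)] $\tau_{r+j}>\delta j+K'$ for some $0\leq j<m$.
\end{itemize}
By the one-sided maximal inequality, each of i) and ii) holds for at most $T_n/K\leq n/20$ values of $r$. The expected number of $r$ satisfying iii) is at most
$$n\sum_{j<m}\lambda_n\big([\delta j+K',\infty)\big)\leq n/10+o(n).$$
For large $n$ in the subsequence, $\sum_{r<n}\one_{H_r}$ thus has mean at least $3n/4$ under $\PP^n$. It is at most $n$, so it is at least $n/2$ with $\PP^n$-probability at least $1/2$. By \eqref{azuma}, $\PP(T_n\leq an)\leq2me^{-\lfloor n/m\rfloor/8}$. This contradicts our assumption.
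\end{proof}

\section{Regeneration of a ballistic polymer}
In this section we assume \textbf{(HC)} and $\PP(A_\ell)>0$. By Proposition \ref{atom}, there is $c_0\in(0,1)$ such that $\liminf Y_t/t>c_0$ a.s.\ on $A_\ell$. Fix $K:=4/c_0$.

An even level $r\geq2$ is \textit{admissible} if $T_r<\infty$ and $T_r-T_{r-2}\leq K$. The level $0$ is always admissible. At an admissible level, $\eta_{T_r}(x\cdot\ell\geq-2)\leq K$. On $A_\ell$ we have a.s.\ $T_r\leq r/c_0$ for large $r$, so the admissible levels have lower density at least $1/2$ among the even ones.

\subsection{Gates}
A \textit{gate} is a path stopped at $T_2$ such that $T_2\leq1$, and $|X_t|\leq3$ and $Y_t>-1/2$ for $t\leq T_2$. Let $\Gamma$ be the set of gates. We have $0<\PP(\Gamma)<1$.

\begin{lemma}\label{gate}
There is a nonzero measure $\nu$ on $\Gamma$ such that $\PP_\eta(X_{\cdot\wedge T_2}\in\cdot\,)\geq\nu$ whenever $\eta(x\cdot\ell\geq-2)\leq K$.
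\end{lemma}
\begin{proof}
Under $\PP$, let $I(y):=\int_0^{T_2\wedge1}f(X_t-y)\cdot\dd B_t$. Since $f$ is Lipschitz, $\E|I(y)-I(y')|^q\leq C_q|y-y'|^q$ for all $q\geq2$. By Kolmogorov's criterion, $I$ has a continuous version, and $I^*:=\sup_{|y|\leq4}|I(y)|$ is finite.

Along a gate, only the restriction $\eta'$ of $\eta$ to $\{|y|\leq4,\ y\cdot\ell\geq-2\}$ acts. By Girsanov's theorem and the stochastic Fubini theorem, the density of $\PP_\eta$ with respect to $\PP$ on $\mathcal F_{T_2\wedge1}$ is, a.s.\ on $\Gamma$,
$$\exp\Big(\int I\,\dd\eta'-\frac12\int_0^{T_2}|f*\eta'(X_t)|^2\dd t\Big)\geq\exp\big(-KI^*-K^2\|f\|^2\big).$$
The right side is positive and does not depend on $\eta$. Let $\nu$ have this density with respect to $\PP$ on $\Gamma$.
\end{proof}

Put $\kappa:=\nu(\Gamma)$. We generate the polymer in successive pieces, from $T_r$ to $T_{r+2}$ with $r$ even. If $r$ is not admissible, the piece is drawn from $\PP_{\eta_{T_r}}$. If $r$ is admissible, we \textit{mark} it with probability $\kappa$. The piece is then drawn from $\nu/\kappa$ if $r$ is marked, and from $(\PP_{\eta_{T_r}}-\nu)/(1-\kappa)$ if it is not. The law of the path is unchanged, and we keep the notation $\PP$. Let $\mathcal G_r$ be generated by the path up to $T_r$ and the marks of the levels below $r$. The shift $\theta_{T_r}$ acts on the marks as well.

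\subsection{Independent blocks}
Let $\mathcal R_r$ be the event that $r$ is marked, that $Y_t>r+3/2$ for all $t\geq T_{r+2}$, and that $A_\ell$ occurs. We then call $r$ a \textit{regeneration level}. For every nonnegative functional $\Psi$ of the marked path,
\begin{equation}\label{restart}
\E\big[\Psi(\theta_{T_r}X);\mathcal R_r\mid\mathcal G_r\big]=\one_{\{r\text{ admissible}\}}\,\E\big[\Psi(X);\mathcal R_0\big].
\end{equation}
Indeed, the first piece is drawn from $\nu$. On $\mathcal R_r$, every later piece stays at distance greater than $1$ from $X[0,T_r]$. The restriction of its law to such pieces does not depend on $X[0,T_r]$, and neither does the admissibility of the later levels.

We claim that $p:=\PP(\mathcal R_0)>0$. Choose an integer $K_0\geq2$ with $\PP(\mathcal C_{K_0})>0$. After a marked gate at $0$, the polymer has a positive probability of reaching the level $K_0+2$ within one more unit of time, while staying above $3/2$. Its past then has mass at most $2$, so it lies in $\mathcal L_{K_0}$. By Lemma \ref{light}, its future lies in $\mathcal C_{K_0}$ with positive probability. This proves the claim.

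By \eqref{restart}, $\PP(\mathcal R_r\mid\mathcal G_r)=p$ at each admissible level. L\'evy's zero--one law shows that there are a.s.\ infinitely many regeneration levels on $A_\ell$. Let $\QQ:=\PP(\,\cdot\mid\mathcal R_0)$, and let $0=r_0<r_1<\cdots$ be the regeneration levels under $\QQ$. The $k$-th \textit{block} $\omega_k$ is the path from $T_{r_{k-1}}$ to $T_{r_k}$. Its levels lie in $(r_{k-1}-1/2,r_k]$.

For $k\geq1$, let $D_{r,k}\in\mathcal G_r$ be the following event: $r$ is admissible, exactly $k$ marked levels $r'<r$ satisfy $Y_t>r'+3/2$ on $[T_{r'+2},T_r]$, and $0$ is one of them. For fixed $r$ these events are disjoint. On $\mathcal R_r$ the path stays above $r-1/2$ after $T_r$, so
$$\mathcal R_0\cap\{r_k=r\}=D_{r,k}\cap\mathcal R_r.$$
Summing \eqref{restart} over $r$, we obtain for nonnegative $\Phi$ and $\Psi$
\begin{equation}\label{blocks}
\E_\QQ\big[\Phi(X_{\cdot\wedge T_{r_k}})\Psi(\theta_{T_{r_k}}X)\big]=\E_\QQ[\Psi]\sum_r\E\big[\Phi(X_{\cdot\wedge T_r});D_{r,k}\big].
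\end{equation}
In particular, the blocks are i.i.d.\ under $\QQ$, up to translation.

\begin{lemma}\label{means}
Under $\QQ$, the variables $r_1$, $T_{r_1}$ and $N(\omega_1)$ have finite means.
\end{lemma}
\begin{proof}
For even $r\geq2$,
$$\QQ(r\text{ is a regeneration level})=\sum_k\PP(D_{r,k})\geq\PP(\mathcal R_0,\ r\text{ admissible}).$$
By Fatou's lemma, the Ces\`aro averages of the right side over even $r$ have lower limit at least $p/2$. The elementary renewal theorem gives $\E_\QQ r_1<\infty$. Hence $T_{r_k}=O(k)$ a.s. A unit ball meets at most three blocks, so by Lemma \ref{cover},
$$\sum_{i\leq k}N(\omega_i)\leq3N(X[0,T_{r_k}])=O(k)\quad\text{a.s.}$$
The converse of the strong law of large numbers gives the other two claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{velocity}]
A block is connected, so its diameter is at most $2N(\omega_k)$, which is integrable. By the strong law, $X_t/t\to v:=\E_\QQ X_{T_{r_1}}/\E_\QQ T_{r_1}$ holds $\QQ$-a.s. We have $v\cdot\ell>0$, and $\QQ\ll\PP$.
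\end{proof}

\section{Opposite velocities in dimension $d\geq3$}

\subsection{A random walk among obstacles}
\begin{lemma}\label{obstacles}
Let $m\geq2$, and let $(\xi_k)_{k\geq1}$ be i.i.d. Let $S_k=x+\Delta(\xi_1)+\dots+\Delta(\xi_k)$, where $\Delta(\xi_1)$ is integrable, centred, and has a density on $\R^m$. Let $O_k=O(\xi_k,\xi_{k+1})$ be random compact subsets of $\R^m$ with $\E N(O_1)<\infty$. Put
$$a_n(x):=\PP(S_{k-1}\notin O_k\text{ for }1\leq k<n).$$
There are $R,c>0$ such that $a_n(x)\geq c/\sqrt n$ for all $n\geq1$ and $|x|\geq R$.
\end{lemma}
\begin{proof}
We first prove that
\begin{equation}\label{polar}
\alpha_n:=\sup_x\PP(S_{k-1}\in O_k\text{ for some }n\leq k<3n)\longrightarrow0.
\end{equation}
Let $\bar S_k:=S_k-x$, and define
$$q_n:=\sup_y\PP(|\bar S_n-y|\leq1),\qquad\Lambda_n:=\bigcup_{k=1}^{2n}(O_k-\bar S_{k-1}).$$
The event in \eqref{polar} says that $S_{n-1}$ belongs to an independent set distributed as $\Lambda_n$. Hence $\alpha_n\leq q_{n-1}\E N(\Lambda_n)$, and clearly $\E N(\Lambda_n)=O(n)$.

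Let $\varphi$ be the characteristic function of $\Delta:=\Delta(\xi_1)$. Since $\Delta$ has a density, $|\varphi(\zeta)|\leq e^{-c|\zeta|^2}$ for $|\zeta|\leq1$. Esseen's inequality \cite{ess} gives
\begin{equation}\label{esseen}
q_n\leq C\int_{|\zeta|\leq1}|\varphi(\zeta)|^n\dd\zeta=Cn^{-m/2}\int_{|\zeta|\leq\sqrt n}|\varphi(\zeta/\sqrt n)|^n\dd\zeta=O(n^{-m/2}).
\end{equation}
This proves \eqref{polar} for $m\geq3$. For $m=2$ there are two cases.

i) Suppose that $\E|\Delta|^2=\infty$. Then $\E(\zeta\cdot\Delta)^2=\infty$ for all $\zeta$ outside a proper subspace. For these $\zeta$, Fatou's lemma gives $n(1-|\varphi(\zeta/\sqrt n)|^2)\to\infty$. By dominated convergence in \eqref{esseen}, $q_n=o(1/n)$.

ii) Suppose that $\E|\Delta|^2<\infty$. Then $\bar S$ returns to every neighbourhood of $0$. As in the Kesten--Spitzer--Whitman theorem, the open $1$-neighbourhood of $\{\bar S_0,\dots,\bar S_{2n}\}$ has expected area
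$$\sum_{k=0}^{2n}\int_{|y|<1}\PP(|\bar S_i+y|\geq1\text{ for }1\leq i\leq k)\,\dd y=o(n).$$
So $\E N(\{\bar S_0,\dots,\bar S_{2n}\})=o(n)$. For every $M$,
$$N(\Lambda_n)\leq C_M\,N(\{\bar S_0,\dots,\bar S_{2n}\})+\sum_{k=1}^{2n}N(O_k)\one_{\{O_k\not\subset B(0,M)\}}.$$
Letting $n\to\infty$ and then $M\to\infty$, we find $\E N(\Lambda_n)=o(n)$.

This proves \eqref{polar}. The event defining $a_n$ depends only on $\xi_1,\dots,\xi_n$. Conditioning on these variables gives
$$a_{4n}(x)\geq a_{2n}(x)-\alpha_na_n(x).$$
Choose $n_0$ with $\alpha_n\leq1/8$ for $n\geq n_0$. Then choose $R$ with $a_{2n_0}(x)\geq1/2$ for $|x|\geq R$, which is possible because the $O_k$ are bounded. For $n\geq n_0$, the inequality $a_{2n}\geq a_n/2$ implies $a_{4n}\geq\frac34a_{2n}$. By induction, $a_{2^{i+1}n_0}(x)\geq\frac12(\frac34)^i$ for $|x|\geq R$. Since $\frac34>2^{-1/2}$ and $a_n$ is nonincreasing in $n$, the lemma follows.
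\end{proof}

\subsection{Two strands running in opposite directions}
Assume \textbf{(HC)} and $d\geq3$. Suppose that $\mathcal V$ contains two vectors of opposite directions, and choose coordinates in which these directions are $\pm e_1$. From now on, the level of $x=(x^1,x^\perp)$ is $x^1$.

Section 5 applies to $\ell=\pm e_1$. We use the signs $\pm$ to distinguish the two sets of objects, and symbols without a sign refer to $+e_1$. By Proposition \ref{atom}, the velocities under $\QQ_\pm$ are the two given vectors. So the transversal displacement of a block is centred under both laws.

Let $W$ be an infinite \textit{backward} concatenation of independent $\QQ_+$-blocks: the first ends at the origin, and each further block ends where the preceding one starts. Let $W_k$ consist of its first $k$ blocks. Let $Z$ be an independent path of law $\QQ_-$, translated to start at $(0,x)$ with $x\in\R^{d-1}$.

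\begin{lemma}\label{avoid}
There are $R,c>0$ such that $\PP(\mathrm{dist}(W_k,Z)>1)\geq c/\sqrt k$ for all $k\geq1$ and $|x|\geq R$.
\end{lemma}
\begin{proof}
The depths of the junctions between blocks, in $W$ and in $Z$, form two independent renewal processes on the even integers. Both have increments of finite mean. Their common points $0=u_0<u_1<\cdots$ form another renewal process, whose renewal sequence is the product of the two. By the renewal theorem this product has a positive limit along an arithmetic progression. So all $u_k$ are finite and $\E u_1<\infty$.

Let $\xi_k$ be the pair of pieces of $W$ and $Z$ between their junctions at the levels $-u_{k-1}$ and $-u_k$, each taken up to translation. The $\xi_k$ are i.i.d. Let $S_k$ be the transversal position of the junction of $Z$ at level $-u_k$, minus that of $W$. Then $S$ is a random walk on $\R^{d-1}$ started at $x$.

Given one of the two paths, the number of blocks of the other in $\xi_1$ is a stopping time, bounded by $u_1/2$. By Wald's identity, the steps of $S$ are integrable and centred. They also have a density. Indeed, for each fixed $u>0$, the transversal position of $Z$ at its first visit to the level $-u$ is independent of $W$. It has a density, because $\QQ_-\ll\PP$ and $\PP$ is locally equivalent to Wiener measure. Finally, $u_1$ takes countably many values.

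The $k$-th pieces of $W$ and $Z$ have their levels in $(-u_k-1/2,-u_{k-1}]$ and $[-u_k,-u_{k-1}+1/2)$ respectively. Hence a piece of $W$ and a piece of $Z$ whose indices differ by two or more are at distance greater than $1$. Let $O_k$ be the set of values of $S_{k-1}$ for which the pieces $k$ and $k+1$ of $W$ would come within distance $1$ of the pieces $k$ and $k+1$ of $Z$. This is a compact set determined by $(\xi_k,\xi_{k+1})$. Since $W_k$ is contained in the first $k$ pieces,
$$\{S_{i-1}\notin O_i\text{ for }1\leq i\leq k\}\subset\{\mathrm{dist}(W_k,Z)>1\}.$$
By Lemma \ref{obstacles}, it remains to prove that $\E N(O_1)<\infty$.

For $j\in\Z$, let $\Sigma_j:=\{y:|y^1+j|\leq2\}$, $w_j:=N(W\cap\Sigma_j)$ and $z_j:=N(Z\cap\Sigma_j)$. Two points that realize a contact in the definition of $O_k$ lie in a common slab $\Sigma_j$ with $u_{k-1}\leq j\leq u_{k+1}$. Therefore
\begin{equation}\label{product}
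N(O_k)\leq C\sum_{j=u_{k-1}}^{u_{k+1}}w_jz_j.
\end{equation}
The shape of a block of $W$ is independent of the level at which it ends, and these levels are distinct integers. A unit ball meets at most seven slabs. So, with $\omega$ the first block of $W$,
$$\E w_j\leq\sum_{h\in\Z}\E N(\omega\cap\Sigma_h)\leq7\,\E N(\omega)<\infty$$
by Lemma \ref{means}. The same argument bounds $\E z_j$, and by independence $\sup_j\E[w_jz_j]<\infty$. Fatou's lemma now gives $\liminf_nn^{-1}\sum_{j=0}^nw_jz_j<\infty$ a.s.

Each $j$ appears in \eqref{product} for at most three values of $k$, and $u_k/k\to\E u_1$. Hence $\liminf_kk^{-1}\sum_{i\leq k}N(O_i)<\infty$ a.s. The sequence $N(O_i)$ is stationary, ergodic and nonnegative, so its mean is finite.
\end{proof}

\subsection{Turning back}
\begin{proof}[Proof of Proposition \ref{opposite}]
We keep the assumption and the notation of \S6.2. For even $r$, the events $U_r:=\{r+2\leq\sup_tX_t^1\leq r+3\}$ are disjoint. Thus
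\begin{equation}\label{sum}
\sum_{k\geq1}\sum_r\PP(U_r\cap D_{r,k})\leq1.
\end{equation}
We show that the inner sum is at least $c/k$.

By \eqref{blocks}, the path up to $T_r$, restricted to $D_{r,k}$ and summed over $r$, has the law of $k$ independent blocks. Seen from its endpoint, it is a copy of $W_k$. With probability $\kappa$ the level $r$ is then marked, and an independent gate $\gamma$ of law $\nu/\kappa$ follows. Let $\eta$ be the occupation measure of $W_k$ and $\gamma$, seen from the end of $\gamma$. Then
\begin{equation}\label{inner}
\sum_r\PP(U_r\cap D_{r,k})\geq\kappa\,\E\Big[\PP_\eta\Big(\sup_tX^1_t\leq1\Big)\Big].
\end{equation}
In these coordinates, $W_k$ ends at level $-2$ and lies below it. It spends a time at most $K$ above the level $-4$, because its last level is admissible. The gate $\gamma$ lies above the level $-5/2$, lasts at most one unit of time, and stays within distance $3$ of the end of $W_k$.

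Consider an independent polymer $X$ of law $\PP$, with the marks for the direction $-e_1$. Let $T$ be its hitting time of the level $-2$, and take $R$ from Lemma \ref{avoid}. Let $H$ be the event that
$$T\leq1,\qquad X^1_t<1\text{ for }t\leq T,\qquad|X_T^\perp|\geq R+10,$$
and that $X$ regenerates at time $T$ in the direction $-e_1$. By \eqref{restart}, $\PP(H)>0$. Moreover, given $H$ and the path up to $T$, the remainder of the path has law $\QQ_-$. It starts at the level of the end of $W_k$, at transversal distance at least $R+7$ from that point. By Lemma \ref{avoid}, the event
$$H':=H\cap\{\mathrm{dist}(W_k,X[T,\infty))>1\}$$
has probability at least $c/\sqrt k$, after averaging over $W_k$ and $\gamma$.

On $H'$ we have $\sup_tX^1_t\leq1$. Before time $T$, $|f*\eta(X_t)|\leq(K+1)\|f\|$. After time $T$, the path stays at distance greater than $1$ from $\gamma$ as well as from $W_k$. Indeed, its first gate is transversally far from $\gamma$, and after that gate it stays below the level $-7/2$. So on $H'$,
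$$\int_0^\infty|f*\eta(X_t)|^2\dd t\leq M:=(K+1)^2\|f\|^2.$$
Lemma \ref{girsanov} gives
$$\PP_\eta\Big(\sup_tX_t^1\leq1\Big)\geq e^{-M}\PP(H'\mid W_k,\gamma)^2.$$
By Jensen's inequality, the right side of \eqref{inner} is at least $\kappa e^{-M}c^2/k$. This contradicts \eqref{sum}.
\end{proof}

\section{Illustration on the lattice}
\begin{proof}[Proof of Theorem \ref{th:walk}]
For a finite integer-valued measure $\eta$ on $\Z^d$, let $\PP_\eta$ be the law of the walk with $L_n$ replaced by $\eta+L_n$. Define $Y_n$, $T_r$, $\eta_n$, $\mathcal L_K$, $A_\ell$ and $\mathcal V$ as before, with sums in place of integrals. At a $K$-light level we again have $\eta_{T_r}\in\mathcal L_K$. Sections 4 and 5 used the diffusion only through the three estimates below, each of which is simpler for the walk.

i) \textit{Erasing a light past.} Let $\eta\in\mathcal L_K$, and consider a path with $Y_n\geq n/K-K$. For $n>K(K+1)$ all neighbours of $X_n$ have positive level, so the transition probabilities under $\PP_\eta$ and $\PP$ agree. At earlier times, the arguments of $w$ are bounded in terms of $K$. The likelihood ratio is therefore bounded above and below by positive constants. This gives Lemma \ref{light}, and hence Proposition \ref{atom}, for every unit vector $\ell$.

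ii) \textit{Backtracks.} Let $\ell=\pm e_i$ and $\delta=1/2$. On $G_m$, for $T_j\leq n\leq T_{j+1}$ and $j<m$,
$$Y_n\geq j-\tau_j\geq j/2-K'\geq n/(2K)-1/2-K'.$$
This is the bound needed in the last step of the proof of Lemma \ref{steady}. That lemma and Proposition \ref{expo} follow for the coordinate directions, and so does \eqref{criterion}.

iii) \textit{Gates.} Let $\ell=\pm e_i$, and let the only gate be the path made of two steps $\ell$. At an admissible level, the visit counts that govern these two steps are at most $K$. So Lemma \ref{gate} holds with $\nu$ a positive multiple of a Dirac mass. On $\mathcal R_r$, after time $T_{r+2}$, the walk consults only sites of level at least $r+1$, which gives \eqref{restart}. To see that $p>0$, let the walk go straight to the level $K_0+2$. Its past then lies in $\mathcal L_1$, and i) applies. Lemma \ref{cover} is trivial. The rest of Section 5 is unchanged, and proves Proposition \ref{velocity} for the coordinate directions.

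As in the proof of Theorem \ref{th:lln}, Proposition \ref{atom} shows that $\mathcal V$ lies on a line through $0$. It is also preserved by the symmetries of $\Z^d$, which fix no such line when $d\geq2$. Hence $\mathcal V=\emptyset$. By iii), $\PP(A_{\pm e_i})=0$ for all $i$, and by ii) the walk is sub-ballistic.
\end{proof}

\end{document}
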